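# The largest product-free subsets of the finite classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\bar G$ be a finite simple group of Lie type over $\mathbb F_q$, and let $m$ be the least index of a proper subgroup. Kedlaya constructed product-free subsets of $\bar G$ of density $c\,m^{-1/2}$. We show that no product-free subset has density greater than $q^Cm^{-1/2}$, where $C$ is an absolute constant. For each fixed $q$, this determines the largest density up to a constant factor.

The proof computes with partial elements, that is, with cosets of pointwise stabilisers. It also extends the polynomial Bogolyubov lemma of Evra, Kindler and Lifshitz from $SL_n(q)$ to all finite simple groups of Lie type.

## 1. Introduction

A subset of a group is *product-free* if it contains no solution of $xy=z$. We write $\operatorname{pf}(G)$ for the largest density of such a subset of a finite group $G$. The problem of estimating it goes back to Babai and Sós [BS85].

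### 1.1. Background

Kedlaya [Ke97] proved that $\operatorname{pf}(G)\ge c\,m^{-1/2}$ if $G$ has a proper subgroup of index $m$. Gowers [Go08] proved that $\operatorname{pf}(G)\le d^{-1/3}$, where $d$ is the least degree of a nontrivial representation.

For classical groups of large rank, Gowers's bound is about $m^{-1/3}$. For unitary groups, and for symplectic groups in odd characteristic, it is only about $m^{-1/6}$. Kedlaya's survey [Ke09] discusses the gap between the two bounds. It shows that Gowers's bound can be essentially optimal for three different sets, so an improvement must use the fact that $x$, $y$ and $z$ lie in the same set.

For alternating groups the gap has been closed. Eberhard [Eb16] obtained the exponent $1/2$ up to a logarithmic factor. Keevash, Lifshitz and Minzer [KLM24] found the extremal sets in large degree.

In $SL_n(q)$, Evra, Kindler and Lifshitz [EKL24] bounded the product-free sets that satisfy a pseudorandomness condition. They also proved a polynomial Bogolyubov lemma for these groups. As far as we know, the correct exponent for arbitrary product-free sets was not known in any family of Lie type.

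### 1.2. Our results

We show that the exponent is $1/2$ for all classical groups of large rank (Theorem 2.3). For fixed $q$ we obtain the exact order of magnitude. Along the way we prove a spectral inequality for pseudorandom subsets of classical groups (Theorem 2.5). It gives the polynomial Bogolyubov lemma in every family of Lie type (Theorem 2.4).

Our starting point is the method of Tout [To15], which follows Ivanov and Kerov [IK99] and Méliot [Me14]. Tout replaces group elements by partial elements, built from cosets of subgroups $K_n^k$. A product of two partial elements is governed by a double class of these subgroups, and $n$ enters only through their indices. His fourth hypothesis fails for the natural subgroups of $GL_n(q)$, but Witt's theorem is a sufficient substitute for estimates. We use this idea in Lemma 3.1, Proposition 3.5 and Lemma 4.2.

We also borrow from other work. The splitting into a structured part and a remainder follows [Eb16, KLM24]. Global sets and the density increment come from [EKL24]. Lemma 4.1 uses the notion of rank of Gurevich and Howe [GH17].

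### 1.3. Further work

Because of the factor $q^C$, Theorem 2.3 says nothing new about groups of small rank, such as $PSL_2(q)$. We do not compute $C$, and we do not describe the extremal sets. Section 6 returns to these points.

## 2. General framework: definitions and main theorems

### 2.1. Hypotheses and definitions

Let $V$ be a space of dimension $n$ over a finite field $\mathbb F$, and let $G$ be one of the following groups.

- (L) $SL(V)$, with $\mathbb F=\mathbb F_q$.
- (U) $SU(V)$, with $\mathbb F=\mathbb F_{q^2}$.
- (S) $Sp(V)$, with $\mathbb F=\mathbb F_q$ and $q$ odd.
- (O) $\Omega(V)$, for a quadratic form over $\mathbb F_q$ with nondegenerate polar form.
- (S′) The stabiliser in $\Omega(V)$ of a nonsingular vector $v_0$, with $q$ even. This group is $Sp_{n-2}(q)$.

Every simple classical group of large rank is a central quotient of such a group. The form $\langle\, ,\rangle$ is linear in the first variable and satisfies $\langle v,w\rangle=\epsilon\overline{\langle w,v\rangle}$ with $\epsilon=\pm1$. Isometries must preserve the quadratic form when there is one.

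**Notation.** Put $Q=|\mathbb F|$ and $N=|V|=Q^n$, and fix a nontrivial additive character $\mathrm e$ of $\mathbb F$. We write $x\lesssim y$ if $x\le Q^Cy$ for an absolute constant $C$, and $x\approx y$ if $x\lesssim y\lesssim x$. "Bounded" means bounded by an absolute constant. We always assume that $n$ is large enough.

The uniform probability measure on $G$ is $\mu$, and $f_A=1_A/\mu(A)$. The symbol $\|\cdot\|$ denotes the $L^2(\mu)$ norm of a function, or the Hilbert–Schmidt norm of a matrix. The mean and the $L^2$ norm for the uniform probability measure on a set $D$ are $\mathbb E_D$ and $\|\cdot\|_D$.

**Definition.** Let $E=\mathbb Fv_0$ in case (S′), and $E=0$ otherwise. A *domain* is a subspace $U\supseteq E$, and its *order* is $\dim U/E$. It is *regular* if the form is nondegenerate on it. Its pointwise stabiliser is $K_U$. A *partial element* with domain $U$ is a coset $gK_U$. It has the same order as $U$, and it is regular if $U$ is.

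In case (L) we adapt these words. A vector is an element of $V$ or of $V^*$. A domain is a sum $U'\oplus U''$ with $U'\le V$ and $U''\le V^*$. The form is evaluation, and is zero on two vectors of the same kind. Isometries must respect the two summands.

The following standard facts replace Tout's hypotheses. See [KL90, Chapters 2 and 4], and [LT24, Lemma 2.2] for H.2.

- **H.1** (Witt). An isometry between domains of order at most $n/4$ that fixes $E$ pointwise extends to an element of $G$.
- **H.2.** If $U$ has order $k\le n/4$, then $N^kQ^{-O(k^2)}\le[G:K_U]\le N^k$.
- **H.3.** A domain of order $k$ lies in a regular domain of order at most $2k$, or $2k+1$ in case (S′). If $U$ is regular of order at most $n/3$, then $K_U$ is a group of type (L), (U), (S) or (O) in dimension at least $n/2$.
- **H.4.** If $U$ has order one, then $K_U$ is perfect. Its quotient by its largest normal unipotent subgroup is quasisimple.

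Let $U$ have order one, and let $U'\supseteq U$ be regular of bounded order. By H.4, the normal closure of $K_{U'}$ in $K_U$ is $K_U$. So a nontrivial representation of $K_U$ stays nontrivial on $K_{U'}$.

### 2.2. Results from the literature

The Weil characters of degree $N^{1/2}$ exist in cases (U) and (S) [Ge77]. There is one in case (U) and there are two in case (S). Let $\tau$ be the permutation character on $V$. We use the following properties of a Weil character $\omega$.

- It has no trivial constituent, $\bar\omega$ is a Weil character, and $\omega\bar\omega=\tau$.
- Its restriction to $K_U$, for $U$ regular, is a multiple of a Weil character.
- A product of three Weil characters is $\tau$ times a Weil character. In case (S), this holds because a nondegenerate ternary quadratic form contains a hyperbolic plane.

**Proposition 2.1.** *A nontrivial irreducible character $\pi$ of $G$ satisfies either $\pi(1)\approx N^{r/2}$ with $r\in\{1,2,3\}$ (type $r$), or $\pi(1)\gtrsim N^2$ (type 4). The number of characters of types 1, 2 and 3 is $\lesssim1$. Types 1 and 3 occur only in cases (U) and (S). In these two cases, a character of type $r\le3$ is a constituent of a product of $r$ Weil characters.*

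For (L) and (U) this is contained in [GLT20], for (O) in [Ng10], and for (S′) in [GT04]. For (S), the degrees are listed in [Ng10]. The last assertion for (S) is the case of rank at most three of the exhaustion conjecture of [GH17], proved in [Kr25].

The trivial character has type 0. Let $f^\pi$ be the projection of $f$ to the span of the matrix coefficients of $\pi$. Let $\mathcal E_r$ be the sum of these spans over type $r$, and let $f^{(r)}$ be the projection to $\mathcal E_r$. The inequality behind [Go08] is
$$\|f_1^\pi*f_2^\pi\|\le\pi(1)^{-1/2}\|f_1^\pi\|\,\|f_2^\pi\|.\tag{1}$$
For real functions put $T(f_1,f_2,f_3)=\mathbb E_{g,h}\,f_1(g)f_2(h)f_3(gh)$. Then $T=T_0+\dots+T_4$, where
$$T_r(f_1,f_2,f_3)=T(f_1^{(r)},f_2^{(r)},f_3^{(r)}),\qquad |T_r|\lesssim N^{-r/4}\prod_i\|f_i^{(r)}\|.\tag{2}$$

Our second input concerns the additive group $\mathrm{Mat}_n(\mathbb F)$. For a function $F$ on it, let $F^{=d}$ be the projection to the span of the characters $\beta\mapsto\mathrm e(\operatorname{tr}Y\beta)$ with $\operatorname{rk}Y=d$. A *$d$-restriction* is a coset of a subgroup $\{\beta:\beta S_1=0,\ \beta^*S_2=0\}$, where $S_1,S_2\le\mathbb F^n$ and $\dim S_1+\dim S_2\le d$. The next result is the level-$d$ inequality of [EKL24], which builds on [EKL23].

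**Proposition 2.2.** *Let $F:\mathrm{Mat}_n(\mathbb F)\to\{0,1\}$ have mean at most $\varepsilon$ on every $d$-restriction. If $\ell\ge4$ is a power of two, then*
$$\|F^{=d}\|^2\le Q^{O(d^2\ell)}\,\varepsilon^{1-2/\ell}\,\mathbb EF.$$

### 2.3. Main theorems

**Theorem 2.3.** *There are absolute constants $c,C>0$ with the following property. Let $\bar G$ be a finite simple group of Lie type over $\mathbb F_q$, and let $m$ be the least index of a proper subgroup. Then*
$$c\,m^{-1/2}\le\operatorname{pf}(\bar G)\le q^Cm^{-1/2}.$$

The lower bound is Kedlaya's. The upper bound is proved in Section 5.

**Example.** In cases (U), (S) and (O), take a singular vector $v$ and a maximal totally singular subspace $X$ not orthogonal to $v$. Let $A$ be the set of $g$ with $gv\in X$ and $\langle gv,v\rangle=1$. If $g,h\in A$, then $\langle ghv,gv\rangle=1$, so $ghv\notin X$. Thus $A$ is product-free, and $\mu(A)\approx N^{-1/2}$.

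**Theorem 2.4.** *There is an absolute constant $C$ with the following property. Let $A$ have density $\alpha>0$ in a finite simple group of Lie type. Then there is a subgroup $H$ of index at most $\alpha^{-C}$ such that $AA^{-1}A$ contains a coset of $H$ and $AA^{-1}AA^{-1}$ contains $H$.*

The proof is in Section 6. Both theorems rest on a third one. Call $A\subseteq G$ *$\zeta$-global* if $\mathbb E_Df_A\le N^{\zeta k}$ for every $k$ and every partial element $D$ of order $k$.

**Theorem 2.5.** *There are absolute constants $c_1,C_1>0$ with the following property. Let $G$ be of type (L), (U), (S) or (O), and let $C_1/n\le\zeta\le c_1$. If $A$ is $\zeta$-global and $\mu(A)\ge N^{-c_1\zeta^2n}$, then*
$$\sum_\pi\pi(1)^{-40\zeta}\,\|f_A^\pi\|^2\le N^{C_1\zeta}.$$

The proof is in Section 4.

**Remark.** For symplectic groups in characteristic two, the orthogonal subgroups are global with respect to the symplectic module, and they violate this inequality. This is why we use the model (S′), in which they become stabilisers of vectors.

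## 3. Partial elements and small representations

### 3.1. Double classes

In a unitary representation of $G$, let $P_U$ be the projection onto the $K_U$-fixed vectors. Call $\xi$ *new for $U$* if $P_U\xi=\xi$ and $P_{U'}\xi=0$ for every domain $U'\subsetneq U$. By induction, the image of $P_U$ is spanned by vectors that are new for domains contained in $U$.

**Lemma 3.1.** *Let $U_1,U_2$ have the same bounded order $k$, and let $U_0=U_1\cap U_2$ have order $k-j$. If $\xi_1,\xi_2$ are unit vectors that are new for $U_1,U_2$ respectively, then $|\langle\xi_2,\xi_1\rangle|\lesssim N^{-j/2}$.*

*Proof.* We use induction on $j$, the case $j=0$ being trivial. Choose bases $(x_a)$ of $U_1$ and $(y_b)$ of $U_2$ modulo $U_0$. For $h\in K=K_{U_0}$, let $\gamma(h)$ be the $j\times j$ matrix $(\langle hy_b,x_a\rangle)$.

By H.1, the double class $K_{U_1}K_{U_2}$ consists exactly of those $h\in K$ with $\gamma(h)=\gamma(1)$ and $U_1\cap hU_2=U_0$. The function $\langle h\xi_2,\xi_1\rangle$ is constant on it. By H.2, its density in $K$ is
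$$[K_{U_1}:K_{U_1+U_2}]\big/[K:K_{U_2}]\gtrsim1.$$

The tuple $(hy_b)$ is uniform on an orbit of size $\gtrsim N^j$. So the elements $h$ with $\dim(U_1\cap hU_2)/U_0=i\ge1$ have density $\lesssim N^{-i}$. For these, induction gives $|\langle h\xi_2,\xi_1\rangle|\lesssim N^{-(j-i)/2}$. It therefore suffices to prove
$$\big|\mathbb E_{h\in K}\,1_{\gamma(h)=\gamma(1)}\langle h\xi_2,\xi_1\rangle\big|\lesssim N^{-j/2}.$$

Expand the indicator in the functions $\eta_\theta(h)=\mathrm e(\sum\theta_{ab}\langle hy_b,x_a\rangle)$. In case (L), take $\theta_{ab}=0$ when $x_a$ and $y_b$ are of the same kind.

If $\theta$ is singular, then $\eta_\theta$ is right invariant under $K_{U'}$ for a domain $U'$ with $U_0\subseteq U'\subsetneq U_2$. Its contribution is zero, since $\xi_2$ is new.

If $\theta$ is invertible, its contribution is bounded by the norm of $\mathbb E_h\,\eta_\theta(h)h$ in the regular representation of $K$. This operator has kernel $\mathrm e(\sum\theta_{ab}\langle h_2y_b,h_1x_a\rangle)$. The kernel is a submatrix of the character table of an abelian group of order $N^j$, with rows and columns indexed by orbits of size $\gtrsim N^j$. So the norm is $\lesssim N^{j/2}/N^j$. ∎

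**Corollary 3.2.** *If an irreducible representation $\pi$ has a nonzero new vector for a domain of bounded order $k$, then $\pi(1)\gtrsim N^k$. In particular, $1_D\in\mathcal E_0\oplus\mathcal E_2$ when $D$ has order one.*

*Proof.* Let $\xi$ be a new unit vector for $U$. The elements $g$ for which $U\cap gU$ has order $i$ have density $\lesssim N^{-i}$. Hence
$$\pi(1)^{-1}=\mathbb E_g|\langle g\xi,\xi\rangle|^2\lesssim\sum_iN^{-i}N^{-(k-i)}\lesssim N^{-k}.$$
When $U$ has order one, the nontrivial constituents of $\operatorname{Ind}_{K_U}^G1$ therefore have degree $\gtrsim N$. They also have degree at most $N$. ∎

### 3.2. Restriction to a partial element

**Lemma 3.3.** *Let $\rho$ be a unitary representation of a finite group, and let $\psi=\operatorname{tr}(M\rho(\cdot))$. The projection of $\psi$ to the irreducible representations of degree at least $d$ has norm at most $\sqrt{\dim\rho}\,\|M\|/d$. If $\rho$ is irreducible, then $\|\psi\|^2=\|M\|^2/\dim\rho$.*

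*Proof.* The second assertion is Schur orthogonality. An irreducible $\sigma$ of degree at least $d$ has multiplicity at most $\dim\rho/d$ in $\rho$. Its component is $\operatorname{tr}(M_\sigma\sigma(\cdot))$, where $M_\sigma$ is the sum of the corresponding diagonal blocks of $M$. Apply Cauchy–Schwarz to this sum, and then the second assertion. ∎

Let $\|\phi\|_*$ be the maximum of $|\mathbb E_D\phi|$ over the partial elements $D$ of order one.

**Proposition 3.4.**

(a) *Let $D$ have order one, or be regular of bounded order. If $\phi\in\mathcal E_1$ or $\phi\in\mathcal E_2$, then $\|\phi-\mathbb E_D\phi\|_D\lesssim\|\phi\|$.*

(b) *Let $D$ have bounded order. Then $\mathbb E_D\phi=0$ for $\phi\in\mathcal E_1$, and $|\mathbb E_D\phi|\lesssim\|\phi\|+\|\phi\|_*$ for $\phi\in\mathcal E_2$.*

(c) *Let $\phi\in\mathcal E_3$. On each $D$ of order one, we can write $\phi=\phi'_D+\phi''_D$ so that*
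$$\|\phi_D'\|_D\lesssim\|\phi\|,\qquad\sum_D\|\phi''_D\|_{L^4(D)}^2\lesssim N\|\phi\|^2.$$

*Proof.* Write $D=gK_U$. For (a) and (c), let $K'=K_{U'}$ for a regular $U'\supseteq U$ of bounded order, with $U'=U$ if $U$ is regular.

We begin with a parity observation in cases (U) and (S). A product of $2a+1\le7$ Weil characters of $K'$ has the form $\tau^a\omega$. It has no trivial constituent, because the stabiliser of $a$ vectors contains a smaller classical group on which $\omega$ has no invariants. So a character of type $r\le3$ occurs in a product of $j\le3$ Weil characters only if $r\equiv j\pmod2$.

There are $\lesssim1$ characters of each type $r\le3$. We may therefore work with one component $\phi=\operatorname{tr}(M\pi(\cdot))$ at a time, where $\|M\|^2=\pi(1)\|\phi\|^2$.

(a) A nontrivial constituent of $\pi|_{K_U}$ has a nontrivial constituent on $K'$. The latter has degree $\gtrsim N^{1/2}$. If $\pi$ has type 2, parity shows that it has degree $\gtrsim N$. Now apply Lemma 3.3 to $\pi|_{K_U}$ and the matrix $M\pi(g)$.

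(b) We have $\mathbb E_D\phi=\operatorname{tr}(M\pi(g)P_U)$. For type 1, Corollary 3.2 gives $P_U=0$.

For type 2, it shows that the image of $P_U$ is spanned by the images of the $P_u$, where $u\subseteq U$ runs over the domains of order one. There are $\lesssim1$ such domains, and each $P_u$ has rank at most $N/\pi(1)\lesssim1$. Take orthonormal bases of their images. By Lemma 3.1, the Gram matrix of their union differs from the identity by a matrix of norm $\lesssim N^{-1/2}$. Its eigenvalues are the nonzero eigenvalues of $\sum_uP_u$. Hence $\|P_U-\sum_uP_u\|\lesssim N^{-1/2}$, and
$$\Big|\mathbb E_D\phi-\sum_u\mathbb E_{gK_u}\phi\Big|\lesssim N^{-1/2}\|M\|\lesssim\|\phi\|.$$
This estimate can be summed over $\pi$, which gives (b).

(c) By parity, the constituents of $\pi|_{K'}$ have type 1 or 3. Counted with multiplicity, their number is at most $\langle\tau^3,1\rangle_{K'}$. This is the number of orbits of $K'$ on $V^3$, which is $\lesssim1$ by H.1.

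Let $\rho$ be the sum of the constituents of $\pi|_{K_U}$ of degree less than $N$, and let $\Pi_U$ be the projection onto it. Only type 1 occurs in $\rho|_{K'}$. So $\dim\rho\lesssim N^{1/2}$, and every constituent of $\rho$ has degree $\gtrsim N^{1/2}$. The other constituents of $\pi|_{K_U}$ have degree $\gtrsim N^{3/2}$. Let $\phi'_D$ be their contribution to $\phi|_D$. Lemma 3.3 gives the first estimate.

What remains is $\phi_D''(gk)=\operatorname{tr}(M_D\rho(k))$, where $M_D=\Pi_UM\pi(g)\Pi_U$. By Lemma 3.3, the mean of $|\phi''_D|^2$ is $\lesssim N^{-1/2}\|M_D\|^2$. By parity, the nontrivial constituents of $\rho\otimes\bar\rho$ have degree $\gtrsim N$. Lemma 3.3, applied to $\rho\otimes\bar\rho$, then gives the same bound for the norm of the nonconstant part of $|\phi''_D|^2$. Thus
$$\|\phi''_D\|^2_{L^4(D)}\lesssim N^{-1/2}\|\Pi_UM\Pi_{gU}\|^2.$$
By Schur's lemma, $\sum_{g\in G/K_U}\Pi_{gU}$ and $\sum_U\Pi_U$ are scalars. Taking traces shows that both are $\lesssim1$. The sum over $D$ is therefore $\lesssim N^{-1/2}\|M\|^2\lesssim N\|\phi\|^2$. ∎

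### 3.3. Products of partial elements of order one

**Proposition 3.5.** *Let $D_i=\{g:gx_i=y_i\}$ be distinct partial elements of order one, with all $x_i\in V$ in case (L). Let $(c_i)$ be probability weights with $c_i\le N^{-1/2}/(2Q)$. Suppose that one of the following holds.*

(i) *No domain of order one contains the $x_i$ for a set of indices of weight more than $1/10$, and the same is true of the $y_i$.*

(ii) *All the $x_i$ are equal to one vector $v$.*

*Then $F=\sum c_if_{D_i}$ satisfies $T(F,F,F)\gtrsim1$.*

*Proof.* Choose three indices independently according to $(c_i)$, and call them $1,2,3$. Choose $g_1\in D_1$ and $g_2\in D_2$ uniformly. Since $\mu(D_3)\approx N^{-1}$, we must show that $g_1g_2x_3=y_3$ with probability $\gtrsim N^{-1}$. Linear independence below is taken modulo $E$.

(i) With probability at least $7/10$, each of the pairs $(x_2,x_3)$, $(y_2,x_1)$ and $(y_1,y_3)$ is independent. Suppose so, and consider the vectors $z$ in the orbit of $x_3$ that are independent of $y_2,x_1$ and satisfy
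$$\langle z,y_2\rangle=\langle x_3,x_2\rangle,\qquad\langle z,x_1\rangle=\langle y_3,y_1\rangle.$$
This imposes at most three independent linear conditions and one norm condition, so there are $\gtrsim N$ such vectors. By H.1, each of the events $g_2x_3=z$ and $g_1z=y_3$ is possible. Each then has probability at least $1/N$. Summing over $z$ gives the result.

(ii) Suppose that $(y_2,v)$ and $(y_1,y_3)$ are independent pairs and that $\langle y_3,y_1\rangle=\langle y_2,v\rangle$. By H.1, the event $g_1y_2=y_3$ then has probability at least $1/N$.

The $y_i$ are distinct, so independence fails with probability $\lesssim N^{-1/2}$. In case (L), the equation always holds. In the other cases, orthogonality of characters gives, for $\lambda\ne0$,
$$|\mathbb E\,\mathrm e(\lambda\langle y_3,y_1\rangle)|\le N^{1/2}\sum c_i^2\le1/(2Q).$$
So $\langle y_3,y_1\rangle$ takes each value with probability at least $1/(2Q)$, independently of $y_2$. ∎

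## 4. Global sets

In Sections 4.1 and 4.2, we exclude case (S′). Put $\Lambda=q$ in case (L), and $\Lambda=Q^{1/2}$ otherwise.

### 4.1. A class of elements of rank two

Let $X$ be a totally singular subspace of dimension $k=\lfloor n/4\rfloor$. For $x,y\in X$, define
$$z_{x,y}(v)=v+\langle v,x\rangle y-\epsilon\langle v,y\rangle x.$$
Let $\nu$ be the law of a random conjugate of $z_{x,y}$, where $(x,y)$ is a uniform linearly independent pair.

In case (L), take instead $X\le V$ and $X'\le V^*$ of dimension $k$ with $X'(X)=0$. Use $1+x\otimes x'+y\otimes y'$, for linearly independent pairs $(x,y)$ in $X$ and $(x',y')$ in $X'$.

The measure $\nu$ is central and symmetric. So it acts on each irreducible $\pi$ by a real scalar $\hat\nu(\pi)$.

**Lemma 4.1.** *If $\pi(1)\le N^{n/20}$, then $\hat\nu(\pi)\ge\frac12\pi(1)^{-4/n}$.*

*Proof.* Let $Z$ be the abelian group generated by the $z_{x,y}$, and let $\psi$ be a character occurring in $\pi|_Z$. The map $(x,y)\mapsto\psi(z_{x,y})$ is a bicharacter of $X$. Its radical is a subspace, say of codimension $r$. Its mean over all pairs is $Q^{-r}=\Lambda^{-2r}$.

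The group $Z$ is central in the unipotent radical of the stabiliser of $X$. The quotient is $V_0\otimes X$, where $V_0=X^\perp/X$. The commutator pairing composed with $\psi$ is the tensor product of the form on $V_0$ and our form of rank $r$ on $X$. Its radical has index $Q^{r(n-2k)}$. Every representation in which $Z$ acts by $\psi$ therefore has dimension at least $\Lambda^{r(n-2k)}$.

In case (L), take $Z=1+X\otimes X'$ and use the stabiliser of $X$ and $X'$. Then $\psi$ is given by a pairing of some rank $r$. The same computations give the mean $\Lambda^{-2r}$ and the dimension bound $\Lambda^{r(n-2k)}$.

In all cases, $\Lambda^{-2r}\ge\pi(1)^{-4/n}$. So the mean character ratio over all pairs is at least $\pi(1)^{-4/n}\ge Q^{-n/5}$. Dependent pairs have probability $\lesssim Q^{-n/4}$, and discarding them loses at most half of this bound. ∎

**Lemma 4.2.** *Let $s=2t\le n/2$ and $\varrho=\operatorname{rk}(h-1)$. Then $\nu^{*t}(h)=0$ if $\varrho>s$, and in all cases*
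$$\nu^{*t}(h)\le Q^{O(t)}\Lambda^{-\Phi_s(\varrho)},\qquad\Phi_s(\varrho)=2\varrho(n-s)+s^2.$$

*Proof.* The first assertion is clear. Let $z$ have law $\nu$. Let $a$ be the dimension of the intersection of the images of $z-1$ and $h-1$. Define $a'$ in the same way for the transposes. Then
$$\varrho+2-a-a'\le\operatorname{rk}(hz-1)\le\varrho+2.$$
Outside case (L) we have $a=a'$, because $\ker(g-1)$ is the orthogonal complement of the image of $g-1$.

The vectors that define $z$ form a uniform partial element. By H.2, their law is $\lesssim$ that of independent uniform vectors. Hence, for $0\le b\le4$,
$$\mathbb P\big(\operatorname{rk}(hz-1)=\varrho+2-b\big)\lesssim\Lambda^{-b(n-\varrho)}.$$
The bound is clear for $t=0$, and $\nu^{*(t+1)}(h)=\mathbb E_z\,\nu^{*t}(hz)$. It now follows by induction, since
$$b(n-\varrho)+\Phi_s(\varrho+2-b)-\Phi_{s+2}(\varrho)=(4-b)(n+\varrho-2s)-4\ge-4.\qquad∎$$

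### 4.2. Proof of Theorem 2.5

Put $\alpha=\mu(A)$. Choose an even integer $t$ between $8\zeta n$ and $10\zeta n$, and put $s=2t$. For real $f$, define
$$\|f\|_\nu^2=\mathbb E_g\sum_hf(g)f(gh)\,\nu^{*t}(h)=\sum_\pi\hat\nu(\pi)^t\|f^\pi\|^2.$$
This is a seminorm because $t$ is even. We will prove that
$$\|1_A\|_\nu^2\le Q^{O(t)}\alpha^2.\tag{3}$$
By Lemma 4.1, this bounds the contribution of the characters with $\pi(1)\le N^{n/20}$. By Parseval's identity, the others contribute at most $N^{-2\zeta n}/\alpha\le1$. So (3) implies the theorem.

**Charts.** Outside case (L), put $\operatorname{sk}(\beta)=\beta-\epsilon\beta^*$ and $\mathfrak a=\operatorname{sk}(\mathrm{Mat}_n(\mathbb F))$. This is the space of skew-hermitian, symmetric or alternating matrices, and $|\mathfrak a|\approx|G|$.

We use the Cayley transform in its geometric form. Give $V\oplus V$ the difference of the two forms. The graph $\Gamma_g$ of each $g\in G$ is a maximal totally singular subspace. A *chart* is a hyperbolic basis of $V\oplus V$. Call $g$ *visible* if $\Gamma_g$ is transverse to the span of the last $n$ basis vectors. In that case, $\Gamma_g$ is the graph of a unique matrix $a(g)\in\mathfrak a$. Comparing intersections of graphs gives
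$$\operatorname{rk}(a(g)-a(g'))=\operatorname{rk}(g-g').\tag{4}$$

There are at most $5|\mathfrak a|$ maximal totally singular subspaces, and the isometry group of $V\oplus V$ is transitive on them. So every $g$ is visible in a random chart with the same probability, which is at least $1/5$. By the triangle inequality, it suffices to prove (3) with $1_A$ replaced by the indicator of the visible part $A'$ in a fixed chart.

In case (L), let $\operatorname{sk}$ be the identity, $a(g)=g$ and $A'=A$. In all cases, let $F(\beta)=1$ if $\operatorname{sk}(\beta)\in a(A')$, and $F(\beta)=0$ otherwise. Then $\mathbb EF\lesssim\alpha$.

**The levels of $F$.** We claim that, for $1\le d\le n/4$, the mean of $F$ on every $d$-restriction is at most
$$Q^{O(d^2)}N^{\zeta d}\alpha.\tag{5}$$
In case (L), a $d$-restriction has density at least $N^{-k}$, where $k=\dim S_1+\dim S_2\le d$. It meets $G$ in a partial element of order $k$, or not at all. So (5) follows from H.2 and globalness.

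In the other cases, put $S=S_1+S_2$ and $k=\dim S$. Split the restriction into cosets of $\{\beta:\beta S=\beta^*S=0\}$. The map $\operatorname{sk}$ sends each coset uniformly onto a coset of $\{a\in\mathfrak a:aS=0\}$, which has density at least $N^{-k}$ in $\mathfrak a$. If $a(g)$ lies in this coset, then $\Gamma_g$ contains a fixed subspace of dimension $k$. All such $g$ lie in one partial element of order $k$, and (5) follows as before.

Put $d_0=c_1\zeta n$, so that $\alpha\ge N^{-\zeta d_0}$. For $1\le d<d_0$, apply Proposition 2.2 with $4d_0/d\le\ell<8d_0/d$. We have $\alpha^{-2/\ell}\le N^{\zeta d}$. If $c_1$ is small, we also have $Q^{O(d^2\ell)}\le N^{\zeta d}$. Therefore
$$\|F^{=d}\|^2\lesssim N^{3\zeta d}\alpha^2.\tag{6}$$
This also holds for $d=0$. For $d\ge d_0$, it follows from Parseval's identity.

**Comparison.** Let $b$ be a uniform $s\times s$ matrix, and let $R$ be a uniform $n\times s$ matrix. Let $R'$ be an independent copy of $R$ in case (L), and $R'=R$ otherwise. Put $\xi=RbR'^*$, and let $\kappa$ be the law of $\operatorname{sk}(\xi)$.

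Let $a\in\mathfrak a$ have rank $\varrho\le s$. With probability at least $\frac1{16}Q^{-\varrho(n-s)}$, the matrix $R$ is injective and its image contains that of $a$. In case (L), we also impose the corresponding condition on $R'$ and $a^*$. Given this, $\operatorname{sk}(\xi)$ is uniform on a set of size at most $\Lambda^{s^2+s}$ that contains $a$. Hence
$$\kappa(a)\ge Q^{-O(t)}\Lambda^{-\Phi_s(\varrho)}.$$
Together with Lemma 4.2 and (4), this gives
$$\|1_{A'}\|_\nu^2\le Q^{O(t)}\,\mathbb E_{\beta,\xi}F(\beta)F(\beta+\xi)=Q^{O(t)}\sum_d\lambda_d\|F^{=d}\|^2,\tag{7}$$
where $\lambda_d$ is an upper bound for the Fourier multiplier $\mathbb P(R'^*YR=0)$ over the matrices $Y$ of rank $d$.

Look only at an off-diagonal $t\times t$ block of $R'^*YR$. It is distributed as the product of independent uniform matrices of sizes $t\times d$ and $d\times t$. The probability that it vanishes is nonincreasing in $d$. For $1\le d\le t$, conditioning on the rank $j$ of the first factor bounds it by
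$$4\sum_{j=0}^dQ^{j(d-j)-td}\le Q^{-td/2}.$$
So we may take $\lambda_d=N^{-4\zeta d}$ for $d\le t$, and $\lambda_d=Q^{-t^2/2}\le\alpha$ for $d>t$. By (6) and Parseval's identity, the last sum in (7) is $\lesssim\alpha^2$. This proves (3). ∎

### 4.3. Arbitrary sets

We now allow case (S′) again. Fix an absolute constant $\zeta\le c_1$ such that $(C_1+80)\zeta\le1/100$.

**Lemma 4.3.** *Let $\alpha=\mu(A)\ge N^{-c_1\zeta^2n/4}$. There is a regular partial element $gK_U$ of order $k$, with $N^{k-1}\le\alpha^{-4/\zeta}$, such that $g^{-1}A\cap K_U$ satisfies the hypotheses of Theorem 2.5 in $K_U$.*

*Proof.* Among regular partial elements $D$, of any order $k$, maximise $N^{-\zeta k/4}\,\mathbb E_D1_A$. The least possible order is $k_0\le1$, and some $D$ of that order has $\mathbb E_D1_A\ge\alpha$. So a maximiser satisfies $\mathbb E_D1_A\ge\alpha N^{\zeta(k-k_0)/4}$. This gives the bound on $k$ and the density hypothesis. In particular, $k\le n/3$.

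By H.3, a partial element of $K_U$ of order $j$ is a disjoint union of regular ones of order at most $2j$. By maximality, passing to any of these multiplies the density by at most $N^{\zeta j/2}$. The natural module of $K_U$ has at least $N^{1/2}$ elements, so the set is $\zeta$-global. ∎

**Proposition 4.4.** *Let $\mu(A)\ge N^{-1}$. Then*
$$\|f_A^{(1)}\|^2\le N^{1/50},\qquad|\mathbb E_A\phi|\le N^{1/100}(\|\phi\|+\|\phi\|_*)\quad(\phi\in\mathcal E_2).$$

*Proof.* Let $\phi$ belong to $\mathcal E_1$ or to $\mathcal E_2$. Apply Lemma 4.3 repeatedly, each time removing the part of the remaining set that lies in the partial element found. Stop when the density falls below $N^{-3}$. This splits $A$ into a remainder and pieces $A_i\subseteq D_i$, where each $D_i$ is regular of bounded order.

By Cauchy–Schwarz, the remainder contributes at most $\|\phi\|$ to $|\mathbb E_A\phi|$. On $D_i$, the function $\phi$ involves only representations of degree at most $N^2$. So Theorem 2.5 gives $|\mathbb E_{A_i}\phi|\le N^{1/200}\|\phi\|_{D_i}$.

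By Proposition 3.4(a) and (b), we have $\|\phi\|_{D_i}\lesssim\|\phi\|+\|\phi\|_*$. This proves the stated inequality for $\phi$ in either space. For $\phi\in\mathcal E_1$ we have $\|\phi\|_*=0$, and the choice $\phi=f_A^{(1)}$ gives the first assertion. ∎

## 5. Proof of the main theorem

For groups of bounded rank we have $m\le q^{O(1)}$, so the upper bound in Theorem 2.3 is trivial. Otherwise, $\bar G$ is a quotient of a group $G$ as in Section 2. Product-free sets lift to $G$ with the same density, and $m\le N$ because $\bar G$ acts nontrivially on the points of the projective space of $V$. It is therefore enough to prove $\operatorname{pf}(G)\lesssim N^{-1/2}$.

Suppose that $A$ is product-free and $\alpha=\mu(A)\ge JN^{-1/2}$, where $J=Q^{C_0}$. The implied constants below do not depend on $C_0$. We take $C_0$ large, and then $n$ so large that $J\le N^{1/20}$. For each nonempty $B\subseteq A$, the function $f=f_B$ satisfies $T(f,f,f)=0$. We will contradict this.

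As long as the remaining set has relative density at least $N^{-1/4}$ in some partial element of order one, remove its intersection with that partial element. This produces disjoint pieces $A_i\subseteq D_i$, with distinct $D_i$ and relative densities $p_i\ge N^{-1/4}$. Call the remainder $A_0$.

### 5.1. The remainder has density at least $\alpha/2$

Take $f=f_{A_0}$ and $\phi=f^{(2)}$. For $D$ of order one, Corollary 3.2 gives $\mathbb E_D\phi=\mathbb E_Df-1$. Hence $\|\phi\|_*\le N^{1/4}$. By Proposition 4.4,
$$\|\phi\|^2=\mathbb E_{A_0}\phi\le N^{1/100}(\|\phi\|+N^{1/4}),$$
so $\|\phi\|^2\le N^{0.27}$. Also $\|f^{(1)}\|^2\le N^{1/50}$ and $\|f\|^2\le2N^{1/2}/J$.

By (2), each of $T_1,\dots,T_4$ is $\lesssim J^{-1}$ in absolute value. Since $T_0=1$, this is a contradiction.

### 5.2. The pieces have total density at least $\alpha/2$

The series $\sum_j2^{-j/20}$ converges. So there is a number $p=2^{-j}\ge N^{-1/4}$ such that the pieces with $p/2<p_i\le p$ have total density $\gtrsim\alpha p^{1/20}$. Keep only these pieces, and write $D_i=\{g:gx_i=y_i\}$.

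In case (L), keep only the pieces whose $x_i$ are of the kind carrying more weight. After applying the inverse transpose automorphism if necessary, we may assume that all $x_i\in V$.

Suppose that one domain of order one contains the $x_i$ for more than a tenth of the weight. Then keep only those pieces, and rewrite the $D_i$ so that all the $x_i$ are equal. If this happens for the $y_i$ instead, first replace $A$ by the product-free set $A^{-1}$. After these steps, one of the two conditions of Proposition 3.5 holds.

Let $B$ be the union of the remaining pieces. Put
$$f=f_B,\qquad c_i=\frac{\mu(A_i)}{\mu(B)},\qquad F=\sum c_if_{D_i},\qquad a^2=\frac{N^{1/2}p^{19/20}}J.$$
Then $f=\sum c_if_{A_i}$. We have $\mu(B)\ge N^{-0.52}$, $a\ge1$ and $Nc_i\lesssim a^2$. In particular, $c_i\le N^{-1/2}/(2Q)$, and Proposition 3.5 gives
$$T(F,F,F)\gtrsim1.\tag{8}$$

**Types 1 and 4.** Proposition 4.4, Parseval's identity and (2) give $|T_1(f,f,f)|+|T_4(f,f,f)|\lesssim J^{-1}$.

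**Type 3.** Let $\phi\in\mathcal E_3$. Proposition 3.4(c) and Hölder's inequality give
$$|\mathbb E_B\phi|\le\sum_ic_i\Big(p_i^{-1/2}\|\phi'_{D_i}\|_{D_i}+p_i^{-1/4}\|\phi''_{D_i}\|_{L^4(D_i)}\Big)\lesssim(p^{-1/2}+p^{-1/4}a)\|\phi\|.$$
For the second term we used Cauchy–Schwarz with the weights $c_i\lesssim a^2/N$. Thus
$$\|f^{(3)}\|^2\lesssim p^{-1}+p^{-1/2}a^2\lesssim N^{1/2}/J,$$
and so $|T_3(f,f,f)|\lesssim J^{-1}$.

**Types 0 and 2.** Two distinct $D_i$ are disjoint, or they meet in a partial element of order two. By H.2,
$$\|F\|^2\lesssim N\max_ic_i+1\lesssim a^2.$$
For $\phi\in\mathcal E_2$, Proposition 3.4(a) gives
$$|\mathbb E_{A_i}\phi-\mathbb E_{D_i}\phi|\le p_i^{-1/2}\|\phi-\mathbb E_{D_i}\phi\|_{D_i}\lesssim p^{-1/2}\|\phi\|.$$
Averaging over $i$ yields $\|f^{(2)}-F^{(2)}\|\lesssim p^{-1/2}$.

By Corollary 3.2, $F=1+F^{(2)}$. Expanding the trilinear form and using (2), we obtain
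$$|1+T_2(f,f,f)-T(F,F,F)|\lesssim N^{-1/2}\big(a^2p^{-1/2}+ap^{-1}+p^{-3/2}\big).$$
The three terms on the right are at most $J^{-1}$, $N^{-1/10}$ and $N^{-1/8}$ respectively.

Altogether, $|T(f,f,f)-T(F,F,F)|\lesssim J^{-1}$. For large $C_0$, inequality (8) now gives $T(f,f,f)>0$. This contradiction proves Theorem 2.3. ∎

## 6. Other applications and open questions

### 6.1. The polynomial Bogolyubov lemma

*Proof of Theorem 2.4.* Let $B$ be a nonempty subset of a finite group $K$, with normalised indicator $f$. Put $\check f(x)=f(x^{-1})$. By (1),
$$\|f*\check f*f-1\|_\infty\le\sum_{\pi\ne1}\pi(1)^{-1/2}\|f^\pi\|^3.\tag{9}$$
If the right side is less than 1, then $BB^{-1}B=K$.

Let $d$ be the least degree of a nontrivial representation. If $\alpha>d^{-1/3}$, Parseval's identity and (9) allow us to take for $H$ the whole group. So assume $\alpha\le d^{-1/3}$. In bounded rank the group has order at most $d^{O(1)}$ [LS74], and we take $H=1$.

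In large rank, lift $A$ to $G$ and apply the same reduction there. Since $d\ge N^{1/3}$, we may assume $\alpha\le N^{-1/9}$. If $\alpha<N^{-c_1\zeta^2n/4}$, then $|G|\le\alpha^{-O(1)}$, and we again take $H=1$.

Otherwise, apply Lemma 4.3, and put $K=K_U$ and $B=g^{-1}A\cap K$. Let $N'$ be the size of the natural module of $K$. By Theorem 2.5, the right side of (9) is at most
$$N'^{\,3C_1\zeta/2}\max_{\pi\ne1}\pi(1)^{-1/2+60\zeta}.$$
This is less than 1, because $\pi(1)\ge N'^{\,1/3}$. Hence $AA^{-1}A\supseteq gK$ and $AA^{-1}AA^{-1}\supseteq gKg^{-1}$. The index of $K$ is at most $N^k\le\alpha^{-9-4/\zeta}$. Take for $H$ the image of $gKg^{-1}$ in the simple group. ∎

### 6.2. Open questions

Our estimates lose a bounded power of $q$ in several places. This matters when the rank is fixed and $q$ grows.

**Question 6.1.** Can the factor $q^C$ in Theorem 2.3 be replaced by an absolute constant? Is this possible at least for $PSL_n(q)$ with $n$ large?

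The proof suggests that a nearly extremal set is governed by the image of a single vector, as in Kedlaya's construction and in the example of Section 2.3.

**Question 6.2.** For fixed $q$ and large $n$, which product-free subsets of the classical groups have the largest size?

## References

[BS85] L. Babai and V. T. Sós, *Sidon sets in groups and induced subgraphs of Cayley graphs*, European J. Combin. 6 (1985).

[Eb16] S. Eberhard, *Product mixing in the alternating group*, Discrete Analysis 2016:2.

[EKL23] D. Ellis, G. Kindler and N. Lifshitz, *An analogue of Bonami's lemma for functions on spaces of linear maps, and 2-2 games*, STOC 2023.

[EKL24] S. Evra, G. Kindler and N. Lifshitz, *Polynomial Bogolyubov for special linear groups via tensor rank*, arXiv:2404.00641.

[Ge77] P. Gérardin, *Weil representations associated to finite fields*, J. Algebra 46 (1977).

[GH17] S. Gurevich and R. Howe, *Small representations of finite classical groups*, Progr. Math. 323, Birkhäuser, 2017.

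[GLT20] R. M. Guralnick, M. Larsen and P. H. Tiep, *Character levels and character bounds*, Forum Math. Pi 8 (2020).

[Go08] W. T. Gowers, *Quasirandom groups*, Combin. Probab. Comput. 17 (2008).

[GT04] R. M. Guralnick and P. H. Tiep, *Cross characteristic representations of even characteristic symplectic groups*, Trans. Amer. Math. Soc. 356 (2004).

[IK99] V. Ivanov and S. Kerov, *The algebra of conjugacy classes in symmetric groups, and partial permutations*, Zap. Nauchn. Sem. POMI 256 (1999).

[Ke97] K. S. Kedlaya, *Large product-free subsets of finite groups*, J. Combin. Theory Ser. A 77 (1997).

[Ke09] K. S. Kedlaya, *Product-free subsets of groups, then and now*, Contemp. Math. 479 (2009).

[KL90] P. Kleidman and M. W. Liebeck, *The Subgroup Structure of the Finite Classical Groups*, Cambridge University Press, 1990.

[KLM24] P. Keevash, N. Lifshitz and D. Minzer, *On the largest product-free subsets of the alternating groups*, Invent. Math. 237 (2024).

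[Kr25] S. Kriz, *Howe duality over finite fields III: Full computation and the Gurevich–Howe conjectures*, preprint, 2025.

[LS74] V. Landazuri and G. M. Seitz, *On the minimal degrees of projective representations of the finite Chevalley groups*, J. Algebra 32 (1974).

[LT24] M. Larsen and P. H. Tiep, *Uniform character bounds for finite classical groups*, Ann. of Math. 200 (2024).

[Me14] P.-L. Méliot, *Partial isomorphisms over finite fields*, J. Algebraic Combin. 40 (2014).

[Ng10] H. N. Nguyen, *Low-dimensional complex characters of the symplectic and orthogonal groups*, Comm. Algebra 38 (2010).

[To15] O. Tout, *A general framework for the polynomiality property of the structure coefficients of double-class algebras*, arXiv preprint, 2015.
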